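\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{S^3}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\core}{\operatorname{core}}

\title{Almost all prime knots are chiral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Conway polynomial of an amphicheiral knot is severely restricted, and amphicheiral knots are scarce in the tables. We prove that they are scarce in general: among prime knots with at most $n$ crossings, the proportion that are amphicheiral tends to zero exponentially. The same holds for invertible knots and for periodic knots. The method also gives a pattern theorem for knot types, as opposed to knot diagrams. As consequences, almost all prime knots are satellites, and the number of prime knots has a well-defined exponential growth rate.
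\end{abstract}

\maketitle

\section{Introduction}

\subsection{The conjecture}
A knot $K\subset\Sph$ is \emph{amphicheiral} if it is preserved by an orientation-reversing homeomorphism of $\Sph$, and \emph{chiral} otherwise. It is \emph{invertible} if some orientation-preserving homeomorphism of $\Sph$ preserves $K$ and reverses its direction.

There is a long line of obstructions to amphicheirality. Hartley and Kawauchi \cite{HK} and Hartley \cite{Har} showed that the Conway polynomial of a strongly amphicheiral or negative amphicheiral knot has the form $f(z)f(-z)$. This fails for some amphicheiral knots \cite{EHW}, but Conant \cite{Con2} has recently proved his conjecture \cite{Con1} that it always holds modulo $4$. Such results treat one knot at a time. Behind them lies the expectation, borne out by the tables \cite{HTW}, that amphicheirality is exceptional. Write $\cP_n$ for the set of prime knots with crossing number at most $n$, and $P_n=|\cP_n|$.

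\begin{conjecture}[Folklore]\label{conj:main}
The proportion of amphicheiral knots in $\cP_n$ tends to zero.
\end{conjecture}

The difficulty is that knots are counted here, not diagrams. Different changes to a diagram may produce the same knot, and a feature of a knot need not be visible in any of its minimal diagrams. It is not even known that crossing number is additive under connected sum; see \cite{Lac}.

\subsection{Main results}
Call $K$ \emph{symmetric} if the pair $(\Sph,K)$ has a diffeomorphism that reverses the orientation of $\Sph$, or reverses the direction of $K$, or is nontrivial of finite order. This includes all amphicheiral, invertible, periodic and freely periodic knots.

\begin{theorem}[Theorem~\ref{thm:sym}]\label{thm:A}
There is $c>0$ such that, for all large $n$, the proportion of symmetric knots in $\cP_n$ is at most $e^{-cn}$. In particular Conjecture~\ref{conj:main} holds.
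\end{theorem}

Along the way we determine the rough growth of $P_n$. It was known to lie between two exponentials \cite{ES,Wel}.

\begin{theorem}[Proposition~\ref{prop:access}]\label{thm:B}
The limit $\lim_{n\to\infty}P_n^{1/n}$ exists.
\end{theorem}

The same argument shows that a typical prime knot contains every possible local feature many times.

\begin{theorem}[Pattern theorem; Theorem~\ref{thm:pattern}]\label{thm:C}
Let $Z$ be a prime $2$-string tangle. There is $c>0$ such that, for large $n$, all but a proportion $e^{-cn}$ of the knots in $\cP_n$ contain at least $cn$ disjoint copies of $Z$.
\end{theorem}

\begin{corollary}[Corollary~\ref{cor:sat}]\label{cor:D}
All but an exponentially small proportion of the knots in $\cP_n$ are non-alternating satellite knots with unknotting number at least $cn$, for some $c>0$. In particular, the proportion of hyperbolic knots in $\cP_n$ tends to zero.
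\end{corollary}

The constants are extremely small, and the results say nothing about the range of the tables, where nearly every knot is hyperbolic.

\subsection{Earlier work}
For random \emph{diagrams}, Chapman \cite{Cha} proved a pattern theorem and showed that almost all diagrams have no symmetry. Thistlethwaite \cite{Thi} showed that alternating links are exponentially rare among prime links. It had been conjectured that almost all prime knots are hyperbolic (see \cite{Ada}). Malyutin \cite{Mal} showed that this conflicts with additivity of crossing number, and Belousov and Malyutin \cite{BM} proved that the proportion of hyperbolic knots does not tend to $1$. These are the closest results we know. We know of no earlier proof of Conjecture~\ref{conj:main} or of Theorem~\ref{thm:B}.

Several ideas below are borrowed. Showing that a class is small by inserting a pattern in many ways is Kesten's method for self-avoiding walks \cite{Kes}. Inserting a local structure into a knot and finding it again topologically is also the strategy of \cite{Mal,BM}. Tangles that cannot occur in the unknot come from Krebes \cite{Kre}, and the dictionary argument of \S\ref{sec:few} is that of Ziv and Lempel \cite{ZL}.

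\subsection{More detail on the method}
We fix a hyperbolic tangle $Y$ without symmetries. Its copies in a prime knot are topologically canonical (\S\ref{sec:gadgets}). A grid of copies of $Y$ along a curve in a diagram, which we call a \emph{fence}, makes the new knot remember what the curve enclosed (\S\ref{sec:fences}). A planar separator theorem cuts any diagram into small blocks along short curves (\S\ref{sec:divide}), and fences let us count these blocks in terms of knots (\S\ref{sec:count}).

The central step is that knots with few copies of $Y$ are rare (\S\ref{sec:few}). Cut such a knot into blocks of polylogarithmic size. If the blocks are of few types, the knot has a short description. If they are of many types, then fencing different sets of blocks gives more different knots than the added crossings can account for. It follows that a typical knot has linearly many copies of $Y$ which can be altered at bounded cost. For a symmetric knot, the symmetry reveals which copies were altered, and this again produces too many knots (\S\ref{sec:sym}).

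\section{Conventions on tangles}\label{sec:conv}

Knots are unoriented and are counted up to isotopy; other conventions change the counts by bounded factors. Prime knots are nontrivial. The letter $C$ and the implied constants in $O(\cdot)$ are absolute, and may change from line to line. Put
\[
\mu=\liminf_{n\to\infty}P_n^{1/n}.
\]
Then $1<\mu<\infty$ by \cite{ES,Wel}. There are at most $C^n$ knot diagrams with $n$ crossings \cite{Tut}. By adding kinks, every knot in $\cP_n$ has a diagram with exactly $n$ crossings. We never need diagrams to be minimal.

A \emph{trivial ball} is a ball meeting the knot in one unknotted arc. If the arc is knotted, we speak of a \emph{local knot}. A sphere meeting a prime knot transversely in two points bounds a trivial ball on exactly one side.

A \emph{division} of a knot diagram $D\subset S^2$ is a nonempty family of disjoint simple closed curves, each of which misses the crossings and meets $D$ transversely. One intersection point on each curve is chosen as its base point. Capping the curves above and below $S^2$ by \emph{hemispheres} gives disjoint spheres. These cut $(\Sph,K)$ into \emph{blocks}, one for each complementary region of the curves. For a block we write
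\[
r=\#\text{crossings},\qquad b=\#\text{boundary points},\qquad h=\#\text{boundary spheres}.
\]
The curves and base points parametrize the boundary spheres. The \emph{type} of a block is its class under orientation-preserving homeomorphisms that respect these parametrizations, possibly permuting the spheres.

A block is \emph{irreducible} if every sphere in it that meets the knot in two points bounds a trivial ball in the block. A \emph{$2$-string tangle} is a block with $h=1$ and $b=4$, so it has no closed components. It is \emph{prime} if it is irreducible and not rational, or equivalently if it is irreducible with incompressible boundary \cite{Lic}.

We use two elementary facts.
\begin{enumerate}
\item[(F1)] Each crossing of a knot diagram has a smoothing which is again a knot diagram. Hence any block can be closed up to a knot by crossingless \emph{caps}, one for each boundary sphere.
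\item[(F2)] A knot divided into $s$ blocks is determined by the list of their types and one of at most $C^s$ \emph{gluing patterns}.
\end{enumerate}
For (F2), fix an order on the boundary spheres of each type. The blocks are the vertices of a tree, and we list them in depth-first order. The pattern records the number $h$ for each block and which sphere leads to its parent. Since $\sum h=2s-2$, there are at most $C^s$ patterns.

\section{Gadgets}\label{sec:gadgets}

We regard knots and tangles as orbifolds with cone angle $\pi$ along the strands. The orbifold of a prime knot is irreducible. By Bonahon--Siebenmann \cite{BS} it has a characteristic splitting along incompressible tori and Conway spheres, unique up to isotopy. Every hyperbolic suborbifold bounded by incompressible Conway spheres is isotopic to a piece of this splitting. We also use the standard fact that a union of irreducible orbifolds along incompressible boundaries is irreducible, and that the gluing surfaces stay incompressible.

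\begin{lemma}\label{lem:Y}
There are non-homeomorphic hyperbolic $2$-string tangles $Y$ and $Y'$, and for each prime $2$-string tangle $Z$ a prime tangle $Y_Z$ made of $Z$ and a surrounding hyperbolic shell, such that:
\begin{enumerate}
\item every self-homeomorphism of $Y$, $Y'$ or $Y_Z$ restricts on the four-punctured boundary sphere to a map isotopic to the identity;
\item the double branched cover $\widetilde Y$ of $Y$ has $\dim H_1(\widetilde Y;\F_3)\ge2$. In particular $\widetilde Y$ does not embed in $\Sph$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the double of the regular ideal octahedron. The dihedral angles are right angles, so $O$ is a hyperbolic orbifold. It is the complement of six balls in $\Sph$, with the twelve edges as strands. Fill the four equatorial cusps with rational tangles to get the shell $W$. Fill the south cusp of $W$ with a rational tangle to get $Y$, or with $Z$ to get $Y_Z$.

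The way a rational tangle pairs its ends depends only on its slope modulo $2$. We require each equatorial filling to join the northern edge to the eastern one. Then $W$ consists of four arcs running from north to south, so no closed components arise.

The group $H_1(\widetilde Y;\F_3)$ depends only on the slopes modulo $3$. Take a face of the octahedron containing the south vertex. We require the slopes at its three vertices to be congruent modulo $3$ to those of the crossingless tangles that close the boundary of this face into a circle. With those crossingless fillings the double cover would have an $S^1\times S^2$ summand and a torus boundary, which gives the inequality in (2). A submanifold of $\Sph$ bounded by a torus has $H_1\cong\mathbb Z$, so $\widetilde Y$ is not one.

Both congruences are met by arbitrarily long slopes. By hyperbolic Dehn surgery \cite{DM}, we may choose the slopes so that $W$ and $Y$ are hyperbolic, and the cores of the fillings have distinct lengths and are shorter than all other closed geodesics. An isometry of $Y$, or an isometry of $W$ preserving the north cusp, then preserves each core. By Mostow rigidity it comes from an isometry of $O$ preserving each cusp and each filling slope. Such an isometry preserves every edge, so it is the identity or the reflection exchanging the two octahedra. The reflection negates the slopes and is excluded.

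Thus a self-homeomorphism of $Y$, or of $W$ preserving the north cusp, induces an inner automorphism of the orbifold group. A cusp subgroup is its own normalizer, so the map on the north boundary sphere also induces an inner automorphism, and is isotopic to the identity. A self-homeomorphism of $Y_Z$ can be isotoped to preserve $W$, by uniqueness of the characteristic splitting. This proves (1). For $Y'$, repeat the construction of $Y$ with much longer slopes.
\end{proof}

\begin{definition}
A \emph{copy} of a tangle in a knot is a ball that is homeomorphic to the tangle, as a pair, preserving orientation. A \emph{gadget} of a prime knot is a copy of $Y$ with incompressible boundary, taken up to isotopy.
\end{definition}

By Lemma~\ref{lem:Y}(1), the boundary of a gadget has a canonical parametrization.

\begin{lemma}\label{lem:gadgets}
Let $K$ be a prime knot.
\begin{enumerate}
\item The gadgets of $K$ can be represented by disjoint balls, and this system is unique up to isotopy. If $K$ is a summand of a knot with $n$ crossings, there are at most $Cn$ of them. The same holds for all balls with incompressible boundary that are homeomorphic to $Y$ or $Y'$ with either orientation.
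\item Any two or more disjoint copies of $Y$ in $K$ are distinct gadgets.
\end{enumerate}
\end{lemma}

\begin{proof}
The balls in (1) are pieces of the characteristic splitting. Each contributes a fixed positive amount to the simplicial volume of the double branched cover. For a knot with $n$ crossings this cover has a triangulation with $O(n)$ tetrahedra, and simplicial volume is additive under connected sum.

For (2), let $Q$ and $Q'$ be disjoint copies. If the tangle complementary to $Q$ had a local knot, then $Q$ would lie in a trivial ball, and $\widetilde Y$ would embed in a ball. If this tangle were rational, then $\widetilde{Q}'$ would embed in a solid torus. Both are impossible by Lemma~\ref{lem:Y}(2). So the complementary tangle is prime, and $\partial Q$ is incompressible.
\end{proof}

\section{Fences}\label{sec:fences}

Let a curve of a division meet the diagram in $b\ge4$ points. Draw three parallel copies of the curve, called \emph{rings}. Together with the $b$ strands they form a cylindrical grid with $3b$ vertices and $2b$ square faces. This graph is $3$-edge-connected, and it stays connected when a vertex is removed.

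Resolve the vertices as follows. On the strand through the base point, smooth each vertex. At every other vertex, let the ring pass over. Each ring then becomes a detour of the base strand, which can be undone by pulling it over the top. So this resolution changes neither the knot nor the blocks.

To \emph{fence} the curve, we instead put a copy of $Y$ at each vertex, pairing the four ends as the resolution does. We use one fixed diagram of $Y$ on the base strand and another elsewhere, placed in a fixed position relative to the grid. The copy at the base vertex of the middle ring is the \emph{key} of the fence. The sphere of the curve is now the union of the middle ring and two hemispheres.

\begin{proposition}\label{prop:fence}
Let a diagram of a knot $K$, with $n$ crossings, be divided into irreducible blocks. Suppose each curve meets it in at least four points, with $B$ points in all. Let $K^*$ be obtained by fencing every curve.
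\begin{enumerate}
\item $K^*$ is prime and has at most $n+CB$ crossings. The $3B$ inserted balls are distinct gadgets.
\item The other gadgets of $K^*$ give disjoint copies of $Y$ in $K$. If there is any other gadget, then some block contains a copy of $Y$.
\item The knot $K^*$ and its set of keys determine $K$, together with its parametrized spheres and its blocks, up to homeomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard the inserted balls as the vertices of a connected spatial graph $\Gamma$, and let $X$ be the orbifold outside these balls. Since $\Gamma$ is connected, a sphere disjoint from $\Gamma$ bounds a ball disjoint from $\Gamma$.

(1) It suffices to show that $X$ is irreducible with incompressible boundary. A compressing disk at a vertex $v$ would separate the four edges at $v$ into two pairs that are not connected in $\Gamma-v$. But three of these edges lead to the rest of the grid, which is connected.

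Let $\Sigma\subset X$ be a sphere meeting $\Gamma$ in two points. All vertices of any one grid lie on the same side of $\Sigma$. If $\Sigma$ meets an edge of a grid, it therefore meets that edge twice, and one side of $\Sigma$ contains only a subarc of the edge. This arc is unknotted, because the edge lies on the boundary of a square face.

Otherwise $\Sigma$ meets the hemispheres in circles. A circle innermost on a hemisphere cuts $\Sigma$ into two disks, and by parity one of them misses $\Gamma$. So the circle can be removed by an isotopy. We may thus assume that $\Sigma$ misses all the spheres of the division. After the vertices are resolved, $\Sigma$ lies in a block and bounds a trivial ball there. This ball contains no middle ring, hence no vertex, so it is a trivial ball in $X$.

(2) By Lemma~\ref{lem:gadgets}, the other gadgets may be taken disjoint from each other and from the vertices. Resolving the vertices gives the first claim.

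Let $Q$ be one of them. We show that $Q$ meets no edge of a grid. If it does, let $F$ be a square face containing that edge. The unknot $\partial F$ cannot contain both strands of $Q$, by Lemma~\ref{lem:Y}(2). So $F\cap\partial Q$ consists of one arc and some circles. The circles can be removed, as $\partial Q$ is incompressible. Then the disk $F\cap Q$ shows that one strand of $Q$ is parallel to $\partial Q$ in the complement of the other. This makes $\partial Q$ compressible in $Q$, a contradiction.

Hence $\partial Q$ meets the spheres of the division only in circles in the hemispheres. These can be removed in the same way, and $Q$ then gives a copy of $Y$ in a block.

(3) Let $f$ be an orientation-preserving homeomorphism between two fenced knots that takes keys to keys. By Lemmas~\ref{lem:gadgets} and~\ref{lem:Y}(1), we may assume that $f$ takes gadgets to gadgets and is the canonical identification on their boundaries. By the proof of (2), a grid can be traced out from its key by following strands from each gadget to the next. So $f$ takes grids to grids, vertex by vertex.

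We may also assume that $f$ matches regular neighborhoods of the grids. On the tube around an edge $e$, it differs from the standard identification by some number $t_e$ of full twists. Let $e$ lie on a middle ring, and let $z,z'$ bound the two square faces containing $e$. They have no other edge in common. Push $z$ upward off the neighborhood of the grid. Its linking number with $z'$ is zero in both knots, while $f$ changes it by $\pm t_e$. Hence $t_e=0$.

So $f$ takes the boundary curves of the hemispheres to those of the corresponding hemispheres. The exterior of $\Gamma$ is irreducible, so systems of disjoint disks in it are determined up to isotopy by their boundaries. We may therefore assume that $f$ matches the parametrized spheres. Resolving the vertices on both sides gives the required homeomorphism.
\end{proof}

Let $M$ be an irreducible block with at least four points on each boundary sphere. Close it up by crossingless caps, which are irreducible blocks, and fence its boundary curves. We call the resulting prime knot a \emph{closure} $\widehat M$. It has at most $r+Cb$ crossings. Together with its set of keys and a choice among its $h+1$ blocks, it determines the type of $M$.

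\section{Dividing a diagram}\label{sec:divide}

To apply Proposition~\ref{prop:fence} we need irreducible blocks. The obstacle is that part of a diagram might be concealed inside a trivial ball. We cannot simply erase such a part, since that might create a local knot.

\begin{definition}
Let $D$ be a diagram of a prime knot. A family of curves is \emph{taut} if there is no trivial ball whose boundary misses their spheres and whose interior contains one of them.
\end{definition}

The blocks of a taut division are irreducible, and each of its curves meets $D$ in at least four points.

Fix a taut division. Call a set $S$ of its blocks taut if the family $\partial S$ of their boundary curves is taut. A union of taut sets is taut, directly from the definition. So every set $S$ of blocks has a largest taut subset $\core(S)$, possibly empty. We call $S$ \emph{slack} if its core is empty. Note that $S\smallsetminus\core(S)$ is always slack.

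\begin{lemma}[Slack blocks can be forgotten]\label{lem:slack}
Let $I$ be a slack set of blocks in a taut division of a diagram of a prime knot $K$. Given the gluing pattern and the types of the blocks not in $I$, there are at most $2^{|I|}$ possibilities for $K$.
\end{lemma}

\begin{proof}
The data determine the components of the complement of the blocks in $I$, and how these are attached to those blocks. We show by induction on $|I|$ that this information leaves at most $2^{|I|}$ possibilities. The case $I=\emptyset$ is clear.

Otherwise $I$ is not taut, so some trivial ball contains a sphere of $\partial I$ and has boundary $\Sigma$ missing these spheres. The blocks in $I$ are irreducible, so $\Sigma$ lies in one of the known components. It bounds no trivial ball within that component, since $K$ is knotted. Fix such a sphere $\Sigma$, depending only on the known information.

For each candidate knot, one side of $\Sigma$ is a trivial ball, and it contains a block of $I$. Specify the side and replace it by an unknotted arc. This yields the same information for the same knot and a proper subset of $I$, which is again slack.
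\end{proof}

\begin{lemma}\label{lem:bond}
A connected plane graph $H$ of maximum degree four, with $v$ vertices and $v$ large, can be split into two connected subgraphs with at least $v/10$ vertices each by deleting $O(\sqrt v)$ edges.
\end{lemma}

\begin{proof}
Discard loops. If for some vertex $x$ a component of $H-x$ has between $v/10$ and $9v/10$ vertices, cut it off. Otherwise each $H-x$, having at most four components, has one with more than $9v/10$ vertices. Following these large components through the tree of cut vertices leads to a $2$-connected subgraph $H_0$. Weight each vertex of $H_0$ by the number of vertices hanging from it, itself included. Each weight is less than $v/10$.

Miller's theorem \cite{Mil} concerns a $2$-connected plane graph with $m$ vertices and faces of bounded size, whose faces carry weights none of which exceeds $2/3$ of the total. It gives a simple cycle of length $O(\sqrt m)$ with at most $2/3$ of the weight on each side. Apply it to the dual of $H_0$, with its edges subdivided. A simple cycle in the dual cuts $H_0$ into two connected parts.
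\end{proof}

\begin{proposition}\label{prop:divide}
Let $R$ be large, and let $D$ be a diagram of a prime knot $K$ with $n>R$ crossings. Unless $K$ is one of at most $C^R$ exceptional knots, $D$ has a taut division such that:
\begin{enumerate}
\item each block has $r\ge R/10$, so there are at most $10n/R$ blocks;
\item the sum of $b$ over all blocks is $O(n/\sqrt R)$;
\item the type of a block with $b$ boundary points belongs to a list of at most $C^{R+b}$ types, depending only on $R$ and $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:bond} repeatedly, until $D$ is cut into connected parts with between $R/10$ and $R$ crossings. Charge each cut equally to the $v$ vertices of the part being cut. Each pays $O(1/\sqrt v)$, and $v$ decreases geometrically, so $O(n/\sqrt R)$ edges are cut in all.

Take the boundary curves of regular neighborhoods of the parts, discarding those that miss $D$. The resulting regions form a tree, in which the parts alternate with crossingless regions. Root the tree at a part and merge each crossingless region with its parent. This gives a division satisfying (1) and (2), with $r\le R$ for each block.

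As long as the family is not taut, choose a trivial ball as in the definition and delete all curves whose spheres it contains. This preserves (1) and (2). We claim that the following also persists:
\begin{itemize}
\item[$(*)$] each region carries a diagram with at most $R$ crossings that represents its block with some local knots tied in.
\end{itemize}
Indeed, the boundary of the trivial ball lies in some block $M$, and $M$ absorbs everything beyond certain of its boundary spheres. Keep the diagram provided by $(*)$ for $M$. Smooth all crossings in the absorbed disks, using (F1). The smoothing changes only the arc inside the trivial ball, so it amounts to tying a local knot. This proves the claim.

If all curves get deleted, then by $(*)$ the knot $K$ is a summand of a knot with at most $R$ crossings. A knot with $m$ crossings has at most $m$ prime summands, by Schubert's uniqueness theorem \cite{Sch} and additivity of genus. So there are at most $C^R$ such $K$.

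Otherwise we reach a taut division. For each block $M$, property $(*)$ shows that a closure $\widehat M$ is a summand of a knot with at most $R+Cb$ crossings. There are at most $C^{R+b}$ such summands. Each has $O(R+b)$ gadgets by Lemma~\ref{lem:gadgets}, hence at most $C^{R+b}$ possible sets of keys. This proves (3).
\end{proof}

\section{Counting blocks}\label{sec:count}

\begin{lemma}\label{lem:tau}
For $r\geq1$, the number $\tau_r$ of irreducible $2$-string tangles with at most $r$ crossings satisfies $\tau_r\le Cr\mu^r$.
\end{lemma}

\begin{proof}
At least a third of these tangles pair their ends in the same way. Adding at most one half twist to each, we obtain $\tau_r/3$ distinct tangles that pair their ends diagonally.

Let $s\ge3$ be odd. Arrange any $s$ of these tangles in a ring, joining consecutive ones by two parallel strands. The result is a knot. The crossingless block outside the tangles is irreducible: a sphere meeting it in two points cannot separate the tangles, and each strand lies on a bigon. Fence the $s$ boundary curves. By Proposition~\ref{prop:fence} we get a prime knot with at most $s(r+C)$ crossings.

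The fenced knot, its set of $s$ keys, and a choice of first tangle determine the sequence of tangles. There are at most $\binom{Csr}{s}\le(eCr)^s$ choices for the keys. Hence
\[
(\tau_r/3)^s\le s\,(Cr)^s\,P_{s(r+C)} .
\]
Let $N\to\infty$ through values with $P_N^{1/N}\to\mu$, and let $s$ be the largest odd number with $s(r+C)\le N$. Taking $s$th roots gives the result.
\end{proof}

A fenced knot with at most $m$ crossings is determined, together with one key, by the irreducible tangle outside that key. So there are at most
\begin{equation}\label{eq:fenced}
\tau_m\le Cm\mu^m
\end{equation}
such knots with a chosen key. Apply this to closures. Each of the other $h-1$ keys is one of $O(r+b)$ gadgets, and $h\le b$. We obtain the following.

\begin{proposition}\label{prop:count}
The blocks with given $r,b,h$ that occur in taut divisions have at most $\mu^r\,C^b\,(r+b)^h$ types. \qed
\end{proposition}

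\section{Knots with few gadgets}\label{sec:few}

\begin{proposition}\label{prop:few}
For large $n$, at most $\mu^n\exp(-n^{0.9})$ knots in $\cP_n$ contain no more than $n^{0.8}$ disjoint copies of $Y$.
\end{proposition}

\begin{proof}
Put $\lambda=\log n$, $R=\lceil\lambda^{1.5}\rceil$ and $J=\lceil\lambda^{0.9}\rceil$. Ignore the $C^R$ exceptional knots of Proposition~\ref{prop:divide}. For each remaining knot $K$ of the kind in question, fix an $n$-crossing diagram and a taut division as in that proposition.

Call a block \emph{small} if $b\le\lambda^{0.85}$ and $h\le\lambda^{0.1}$. Since $\sum b=O(n\lambda^{-0.75})$ and $\sum h=O(n\lambda^{-1.5})$, all but $O(n\lambda^{-1.6})$ blocks are small. Let $U$ be the set of small blocks whose type occurs at most $R^2$ times in the division, and let $V=\core(U)$.

\smallskip
\emph{Step 1: we may assume $|V|>n/R^2$.}
Suppose that $|V|\le n/R^2$. We describe $K$, giving the logarithm of the number of choices for each item.
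\begin{itemize}
\item The gluing pattern, the numbers $b$, and which blocks are small, in $U$ or in $V$: $O(n/\sqrt R)$.
\item The types of the blocks that are not small: $O(n\lambda^{-0.1})$, by Proposition~\ref{prop:divide}(3).
\item The types of the blocks in $V$: $O(n/R)$, for the same reason.
\item A dictionary of the types of the small blocks not in $U$. There are at most $n/R^2$ such types, so this costs $O(n/R)$.
\item For each small block not in $U$, its entry in the dictionary: $O(\lambda n/R)$.
\end{itemize}
The remaining blocks form the slack set $U\smallsetminus V$. By Lemma~\ref{lem:slack}, they cost $O(n/R)$. The total is $o(n)$, so there are only $e^{o(n)}$ such knots.

\smallskip
\emph{Step 2: a dichotomy.}
Let $S_0=V$, and obtain $S_{j+1}$ from $S_j$ by keeping each block independently with probability $1/2$. Let $a_j$ be the expected size of $\core(S_j)$, so that $a_0=|V|$. Since $4^{-J}n/R^2\ge n^{0.95}$ for large $n$, one of the following holds:
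\begin{enumerate}
\item[(a)] $a_J\ge n^{0.95}$;
\item[(b)] for some $j<J$ we have $a_j\ge n^{0.95}$ and $a_{j+1}\le a_j/4$.
\end{enumerate}

\smallskip
\emph{Step 3: knots satisfying \textup{(a)}.}
Let $A\subseteq V$ be taut with $|A|=k\ge1$, and let $K_A$ be obtained by fencing $\partial A$. It is prime and has at most $n+Ck\lambda^{0.85}$ crossings. By Proposition~\ref{prop:fence}(2) and the hypothesis on $K$, it has at most $3k\lambda^{0.85}+n^{0.8}$ gadgets. So there are at most $\exp(O(k\lambda^{0.85})+n^{0.8})$ ways to specify the keys and to say which of the resulting blocks belong to $A$.

By Proposition~\ref{prop:fence}(3), these data determine $K$ and the types of the blocks in $A$. They therefore determine $A$ up to $R^{2k}$ possibilities. Put $p=2^{-J}$. By \eqref{eq:fenced}, and since $\lambda^{0.85}=o(J)$, the number of pairs $(K,A)$ with $|A|=k$ is at most $\mu^n\exp(2n^{0.8})\,p^{-k/4}$. Summing over $k\ge1$,
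\begin{equation}\label{eq:upper}
\sum_{K}\ \sum_{\emptyset\ne A\text{ taut}}p^{|A|/2}\ \le\ \mu^n\exp(2n^{0.8}).
\end{equation}
On the other hand, $\Pr[\core(S_J)=A]\le\Pr[A\subseteq S_J]=p^{|A|}$. For each $K$ satisfying (a), Jensen's inequality gives
\[
\sum_{A\text{ taut}}p^{|A|/2}\ \ge\ \mathbb E\big[p^{-|\core(S_J)|/2}\big]\ \ge\ p^{-a_J/2}\ \ge\ 1+\exp(n^{0.95}).
\]
The empty set contributes $1$ to this sum. Comparing with \eqref{eq:upper}, at most $\mu^n\exp(2n^{0.8}-n^{0.95})$ knots satisfy (a).

\smallskip
\emph{Step 4: knots satisfying \textup{(b)}.}
Put
\[
A=\core(S_j),\qquad I=(A\cap S_{j+1})\smallsetminus\core(S_{j+1}).
\]
The set $I$ is slack. Since $\core(S_{j+1})\subseteq A\cap S_{j+1}$, we have $\mathbb E|I|=a_j/2-a_{j+1}\ge a_j/4$. So for some outcome $|I|\ge|A|/8+a_j/8$. Fix such an outcome and put $i=|I|$. Then $i\ge n^{0.95}/8$ and $|A|\le8i$.

Divide the diagram along $\partial A$ only. This is a taut division with $O(i\lambda^{0.1})$ curves and $O(i\lambda^{0.85})$ boundary points. Its blocks outside $I$ have at most $n-iR/10$ crossings in all. Specify the gluing pattern, the set $I$, and the numbers $r,b,h$ and the type of each block outside $I$. By Proposition~\ref{prop:count} and Lemma~\ref{lem:slack}, the number of possibilities for $K$ is at most
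\[
\mu^{\,n-iR/10}\exp\big(O(i\lambda^{1.1})\big)\ \le\ \mu^ne^{-i}.
\]
Sum over $i\ge n^{0.95}/8$. Together with Steps 1 and 3, this proves the proposition.
\end{proof}

\section{Symmetric knots}\label{sec:sym}

Proposition~\ref{prop:few} provides gadgets, but does not say that they can be seen in a diagram. We now apply it to blocks of bounded size, to find gadgets that can be altered cheaply.

For $X=Y'$ or $X=Y_Z$, fix an identification of $\partial X$ with $\partial Y$ that matches the pairings of the ends. To \emph{switch} a gadget is to replace it by $X$ using this identification. Switching gadgets of a prime knot gives a prime knot, in which the new balls have incompressible boundary. By Lemma~\ref{lem:Y}(1), the switch can be undone canonically once the new balls are known.

\begin{proposition}\label{prop:access}
We have $\lim P_n^{1/n}=\mu$. Moreover, there are constants $\varepsilon>0$ and $C_X$, with $\varepsilon$ independent of $X$, such that for large $n$ all but $\mu^ne^{-\varepsilon n}$ knots in $\cP_n$ have the following property. The knot has a set of at least $\varepsilon n$ \emph{accessible} gadgets, such that switching any $k$ of them gives a knot in $\cP_{n+C_Xk}$.
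\end{proposition}

\begin{proof}
Let $R$ be a large constant. For each non-exceptional $K\in\cP_n$, divide an $n$-crossing diagram as in Proposition~\ref{prop:divide}. By part (3) of that proposition there is an absolute constant $A$ such that the blocks with $b\le R^{3/4}$ have at most $\mu^{AR/2}$ types. We sort the blocks into four kinds, and bound the logarithm of the number of types available to each once $r,b,h$ are given.
\begin{enumerate}
\item \emph{Wide} blocks have $b>R^{3/4}$. There are $O(nR^{-5/4})$ of them. Each costs $O(R+b)$, so together they cost $O(nR^{-1/4})$.
\item \emph{Long} blocks have $b\le R^{3/4}$ and $r>AR$. Each costs at most $\frac12r\log\mu$.
\item \emph{Rich} blocks have $b\le R^{3/4}$ and $r\le AR$, and contain a copy of $Y$. By Proposition~\ref{prop:count} each costs at most
\[
r\log\mu+O(R^{3/4}\log R)\le r(\log\mu+R^{-0.2}).
\]
\item \emph{Bare} blocks have $b\le R^{3/4}$ and $r\le AR$, and contain no copy of $Y$. Crossingless caps contain none either, since their double branched covers are handlebodies. By Proposition~\ref{prop:fence}(2), a closure then has only $3b$ gadgets. By Lemma~\ref{lem:gadgets}(2) it has at most $3b$ disjoint copies of $Y$, so Proposition~\ref{prop:few} applies to it. Each bare block thus costs at most
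\[
r\log\mu-r^{0.9}+O(R^{3/4}\log R)\le r(\log\mu-R^{-0.15}).
\]
\end{enumerate}
The gluing pattern, the kinds and the numbers $r,b,h$ cost $O(n/\sqrt R)$ in all. Adding up,
\[
\log P_n\le n\big(\log\mu+R^{-0.2}+O(R^{-1/4})\big)
\]
for large $n$. As $R$ is arbitrary and $\mu$ is the lower limit, this proves the first claim.

Now fix $R$. If the rich blocks contain at most $n/2$ crossings, the same sum is at most $n(\log\mu-\frac14R^{-0.15})$. So all but exponentially few knots have at least $n/(2AR)$ rich blocks. Choose a copy of $Y$ in each. These are distinct gadgets by Lemma~\ref{lem:gadgets}(2), and we declare them accessible.

There are only finitely many diagrams of rich blocks, and we make the choice of copy once for each. By general position, the block obtained by switching this copy has a diagram in the same planar region. Let $C_X$ bound the crossing numbers of these finitely many diagrams.
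\end{proof}

For a prime knot $K$, let $\mathcal Q(K)$ be the system of balls with incompressible boundary that are homeomorphic to $Y$ or $Y'$, with either orientation. The knot passes twice through each ball, and these passages are cyclically ordered along $K$. By Lemma~\ref{lem:gadgets}(1), any homeomorphism of $(\Sph,K)$ can be isotoped to preserve $\mathcal Q(K)$. It then acts on the passages by a dihedral permutation. For $K\in\cP_n$ the dihedral group in question has order $O(n)$. In particular:
\begin{equation}\label{eq:orbit}
\text{a set of gadgets of $K$ has only $O(n)$ images under homeomorphisms of $(\Sph,K)$.}
\end{equation}

\begin{theorem}\label{thm:sym}
For some $c>0$ and all large $n$, at most $e^{-cn}P_n$ knots in $\cP_n$ are symmetric.
\end{theorem}

\begin{proof}
Since $P_n=\mu^{n+o(n)}$, we need only bound the set $\mathcal A$ of symmetric knots in $\cP_n$ that have $\varepsilon n$ accessible gadgets. For $K\in\mathcal A$ fix a diffeomorphism $g$ as in the definition of symmetric. If $g$ reverses the orientation of $\Sph$ or of $K$, isotope it to preserve $\mathcal Q(K)$. Otherwise $g$ has finite order, and we choose $\mathcal Q(K)$ to be invariant. This is possible by the equivariant torus decomposition of Meeks and Scott \cite{MS}, applied to the double branched cover.

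We claim that $g$ moves every ball of $\mathcal Q(K)$. If it preserved a ball, then by Lemma~\ref{lem:Y}(1) it would preserve the orientation of its boundary and fix the four endpoints. It would thus preserve the orientations of $\Sph$ and of $K$, and so have finite order. An orientation-preserving periodic map of $S^2$ with four fixed points is the identity. So $g$ would fix a sphere pointwise, and would itself be the identity.

The graph joining each ball $Q$ to $g(Q)$ therefore has no loops and has maximum degree two. Hence there is a set $T$ of at least $\varepsilon n/3$ accessible gadgets with $T\cap g(T)=\emptyset$. For a $k$-element subset $S\subseteq T$, let $K_S\in\cP_{n+C_{Y'}k}$ be obtained by switching the gadgets in $S$ to $Y'$.

Switching only replaces hyperbolic pieces of the characteristic splitting. So $\mathcal Q(K_S)$ is identified with $\mathcal Q(K)$, with the same cyclic order of passages. Let $\pi$ be the dihedral permutation induced by $g$. Then $S$ is exactly the set of balls of $\mathcal Q(K_S)$ that are homeomorphic to $Y'$ and whose image under $\pi$ is homeomorphic to $Y$.

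Thus $K_S$ and $\pi$ determine the pair $(K,S)$ up to homeomorphism. There are $O(n)$ choices of $\pi$, so by \eqref{eq:orbit}
\[
|\mathcal A|\binom{\lceil\varepsilon n/3\rceil}{k}\le Cn^2\,P_{n+C_{Y'}k}=\mu^{\,n+C_{Y'}k+o(n)} .
\]
Take $k=\lfloor\delta n\rfloor$, with $\delta>0$ so small that $\varepsilon/(3\delta)\ge e\mu^{C_{Y'}}$. The binomial coefficient is at least $(\varepsilon/3\delta)^k$. Hence $|\mathcal A|\le\mu^{n+o(n)}e^{-k}$, as required.
\end{proof}

\begin{theorem}\label{thm:pattern}
Let $Z$ be a prime $2$-string tangle. For some $c>0$ and all large $n$, at most $e^{-cn}P_n$ knots in $\cP_n$ contain fewer than $cn$ disjoint copies of $Z$.
\end{theorem}

\begin{proof}
Let $X=Y_Z$ and $k=\lfloor\delta n\rfloor$. Let $\mathcal A$ be the set of knots in $\cP_n$ that have $\varepsilon n$ accessible gadgets and at most $k$ disjoint copies of $Z$. For $K\in\mathcal A$, switch a set $S$ of $k$ accessible gadgets to $X$, obtaining $K_S$.

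Consider the copies of $X$ in $K_S$ with incompressible boundary. Their boundaries belong to the characteristic splitting, and each copy contains the same bounded number of its pieces. So no two distinct copies are nested, and for large $n$ no two cover $\Sph$. They may therefore be taken disjoint. Those not coming from $S$ give disjoint copies of $Z$ in $K$, so there are at most $2k$ in all.

Hence $K_S$ determines $(K,S)$ up to homeomorphism and at most $4^k$ choices. By \eqref{eq:orbit},
\[
|\mathcal A|\binom{\lceil\varepsilon n\rceil}{k}\le Cn\,4^k\,P_{n+C_Xk}.
\]
Choose $\delta$ with $\varepsilon/\delta\ge4e\mu^{C_X}$ and conclude as before.
\end{proof}

\begin{corollary}\label{cor:sat}
For some $c>0$ and all large $n$, all but $e^{-cn}P_n$ knots in $\cP_n$ are non-alternating satellite knots with unknotting number at least $cn$.
\end{corollary}

\begin{proof}
Let $Z_0$ consist of two parallel copies of a knotted arc. It is a prime tangle, and its exterior contains an incompressible torus bounding a knot exterior. Let $Z$ be the sum of $Y$ and $Z_0$, attached along a disk containing one end of each strand of $Z_0$. Then $Z$ is prime \cite{Lic}, and the torus is incompressible in its exterior.

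Since $Z$ contains $Y$, the proof of Lemma~\ref{lem:gadgets}(2) shows that two or more disjoint copies of $Z$ in a prime knot $K$ have incompressible boundary. The torus is then incompressible in the exterior of $K$. It is not boundary-parallel, since it lies in a ball that does not contain $K$. So $K$ is a satellite, and it is non-alternating by Menasco's theorem \cite{Men}.

Finally, suppose $K$ contains $m$ disjoint copies of $Y$. The first homology with $\F_3$ coefficients of its double branched cover surjects onto a sum of $m$ copies of $H_1(\widetilde Y,\partial\widetilde Y;\F_3)$. The image of $H_1(\partial\widetilde Y;\F_3)$ in $H_1(\widetilde Y;\F_3)$ has dimension one, so each summand is nonzero by Lemma~\ref{lem:Y}(2). By Wendt's bound \cite{Wen}, the unknotting number of $K$ is at least $m$. Now apply Theorem~\ref{thm:pattern} to $Z$.
\end{proof}

\section{Questions}

\begin{question}
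Theorem~\ref{thm:A} does not name an invariant that detects the chirality. Does the mod $4$ condition of \cite{Con2} fail for almost all knots in $\cP_n$? Our argument compares exponential growth rates, so it is suited to conditions that hold with exponentially small probability.
\end{question}

\begin{question}
An amphicheiral knot ought to be determined by about half of a diagram. Is the growth rate of amphicheiral prime knots equal to $\sqrt\mu$? We have shown only that it is less than $\mu$.
\end{question}

\begin{question}
Hyperbolic knots are exponentially rare in $\cP_n$, so Theorem~\ref{thm:A} says nothing about proportions among them. Are almost all hyperbolic knots chiral? Does the theorem remain true when composite knots are included?
\end{question}

\end{document}
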